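\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\thi}{\vartheta}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The des Cloizeaux--Pearson law as an operator inequality]
{The des Cloizeaux--Pearson dispersion law\\ as an operator inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

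\begin{abstract}
We consider the antiferromagnetic spin-$1/2$ Heisenberg ring of even length $N$.
We prove that every eigenstate of momentum $k$ has excitation energy at least
$\frac\pi2|\sin k|$, with no error term, and that in every momentum sector this
bound is attained up to $C/N$. Hence the des Cloizeaux--Pearson curve is the
lower edge of the energy-momentum spectrum. The same holds for the XXZ ring with
anisotropy $\Delta=\cos\ga\in[0,1]$, with $\frac\pi2$ replaced by
$\frac{\pi\sin\ga}{2\ga}$. Nothing is assumed about complex Bethe roots.
The proof uses discrete Wronskians to show that the ground state eigenvalue of
the transfer matrix dominates all other eigenvalues in a complex strip.
\end{abstract}

\maketitle

\section{Introduction}

The Hamiltonian of a periodic spin chain commutes with the translation, so its
eigenstates have an energy $E$ and a momentum $k$. A basic problem is to find
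the lowest energy at a given momentum. For the antiferromagnetic Heisenberg
chain, des Cloizeaux and Pearson \cite{CP} proposed in 1962 the answer
\[
E-E_0=\frac\pi2\,|\sin k|
\]
in the limit of long chains, where $E_0$ is the ground state energy. They
computed the energies of a particular family of Bethe states with real roots,
and took these states to be the lowest ones on the evidence of short chains.
The anisotropic chain was treated in the same way in \cite{CG}. Faddeev and
Takhtajan \cite{FT} interpreted the curve as the lower edge of the spinon
continuum, using the string hypothesis for complex Bethe roots.

The energies of particular states bound the lowest energy from above. A lower
bound must take into account all eigenstates, including those with complex or
singular roots. Yang and Yang \cite{YY} identified the lowest state at a given
magnetization by the Perron--Frobenius theorem, but that theorem does not apply
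at a given momentum. The rigorous asymptotic results of \cite{Kz,DKKMT} concern
states with real roots. The string hypothesis is studied in the recent preprint
\cite{SH}, which is not used here. To our knowledge, the lower bound has not been
proved in the literature.

In this paper we consider the Hamiltonian
\begin{equation}
\label{H}
H=\sum_{j=1}^N\bigl(S^x_jS^x_{j+1}+S^y_jS^y_{j+1}+\Delta\,S^z_jS^z_{j+1}\bigr),
\qquad \Delta=\cos\ga,\quad 0\le\ga\le\frac\pi2,
\end{equation}
on a ring of even length $N$. Let $\omega_N(k)$ be the least eigenvalue of
$H-E_0$ at momentum $k$, and let $v=\pi\sin\ga/(2\ga)$, so that $v=\pi/2$ for
$\Delta=1$. We prove that
\begin{equation}
\label{main}
v\,|\sin k|\ \le\ \omega_N(k)\ \le\ v\,|\sin k|+\frac CN
\end{equation}
for all even $N\ge4$ and all $k\in\frac{2\pi}N\Z$, with an absolute constant $C$,
see Theorems \ref{lower} and \ref{law}. The left inequality says more than the
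prediction of \cite{CP,CG}, since it holds for every finite ring. We also show
that the energy-momentum spectrum fills the whole region above the curve as
$N\to\infty$, see Corollary \ref{region}.

The left inequality comes from a property of the transfer matrix. We show that
its ground state eigenvalue $\tau_0(u)$ satisfies
\[
|\tau(u)|\le|\tau_0(u)|,\qquad |\Im u|\le1/2,
\]
for every eigenvalue $\tau(u)$, see Theorem \ref{dom} and Corollary \ref{norm}.
The ratio $\tau/\tau_0$ maps the strip to the closed unit disk. Its value at
$u=i/2$ gives the momentum, and its derivative there gives the excitation energy.
The Schwarz--Pick lemma then yields the bound.

To compare $\tau$ and $\tau_0$ we use the discrete Wronskians of Baxter's
difference equation. For this description of the spectrum see
\cite{KLWZ,PS,MTV} and \cite[Section 6]{GRTV}. The Wronskians satisfy Pl\"ucker
relations. We select a sequence of these relations by the Euclidean algorithm
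applied to $\pi/\ga$, as is done for the thermodynamic equations in
\cite{TS,KSS}. Such relations are usually solved under an assumption on the zeros
of each eigenvalue, see \cite{KP}. Here we locate zeros only for the ground
state, see Lemma \ref{pos}, and handle all other states by the maximum principle.

The right inequality in \eqref{main} is proved in Section \ref{sec up} by the
counting function method, cf.~\cite{VW,Kz}. We give the details because we need
an estimate that is uniform up to the edge of the distribution of roots.
It follows that the states of \cite{CP} are the lowest ones up to $C/N$.
We do not prove that they are exact minimizers for finite $N$.

\section{Transfer matrices and discrete Wronskians}

\subsection{Transfer matrix}
Throughout, $N\ge4$ is even. The operator \eqref{H} acts on $(\C^2)^{\otimes N}$,
where $S^x,S^y,S^z$ are the Pauli matrices divided by two and the site $N+1$ is
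the site $1$. Set $S^\pm=S^x\pm iS^y$ and
\[
\sh u=\frac{\sinh\ga u}\ga,\qquad \phi(u)=(\sh u)^N,\qquad
\kappa=\frac{\sin\ga}\ga,\qquad v=\frac{\pi\kappa}2,\qquad p=\frac\pi\ga .
\]
For $\ga=0$ all formulae are understood as limits. Define
\[
L(u)=\begin{pmatrix}\sh(u+iS^z)&i\kappa\,S^-\\ i\kappa\,S^+&\sh(u-iS^z)\end{pmatrix},
\qquad T(u)=\tr\,L_N(u)\cdots L_1(u),
\]
where the entries of $L_j$ act at the $j$-th site. The operators $T(u)$ commute,
the operator $U=T(i/2)/\phi(i)$ is the translation by one site, and
\begin{equation}
\label{HT}
H=\frac{i\kappa}2\,T(i/2)^{-1}\,T'(i/2)-\frac{N\Delta}4,
\end{equation}
see \cite{KBI}. A vector has \emph{momentum} $k$ if $U$ acts on it as $e^{ik}$.

Taking the adjoint of each entry of $L(u)$ gives $\si^yL(\bar u)\si^y$, where
$\si^y$ is the Pauli matrix. Hence $T(u)^*=T(\bar u)$, and the operators $T(u)$
have a common orthonormal eigenbasis. By an \emph{eigenvalue} $\tau(u)$ we mean
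the eigenvalue of $T(u)$ on a common eigenvector. It satisfies
$\tau(\bar u)=\overline{\tau(u)}$. For $\ga>0$ we have
$L(u+ip)=-\si^zL(u)\si^z$, so $\tau$ and $\phi$ have period $ip$.

\subsection{Fusion}
Let $p>2$ be irrational. Consider the space with a basis $e_0,\dots,e_{n-1}$ and
the operators
\[
Xe_j=\Bigl(\frac{n-1}2-j\Bigr)e_j,\qquad
X^+e_j=\frac{\sin j\ga}{\sin\ga}\,e_{j-1},\qquad
X^-e_j=\frac{\sin(n-1-j)\ga}{\sin\ga}\,e_{j+1}.
\]
Replacing $S^z,S^\pm$ by $X,X^\pm$ in $L(u)$ gives an operator $L^{(n)}(u)$ on
$\C^n\otimes\C^2$. Regard $\C^2$ as a site and put
$T_n(u)=\tr_{\C^n}L^{(n)}_N(u)\cdots L^{(n)}_1(u)$. Then $T_0=0$, $T_1=\phi$ and
$T_2=T$. The fusion relations \cite{KR} say that for $n\ge1$,
\begin{multline}
\label{fus}
T\bigl(u+\tfrac{in}2\bigr)\,T_n(u)=
\phi\bigl(u+\tfrac{i(n+1)}2\bigr)\,T_{n-1}\bigl(u-\tfrac i2\bigr)\\
+\phi\bigl(u+\tfrac{i(n-1)}2\bigr)\,T_{n+1}\bigl(u+\tfrac i2\bigr).
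\end{multline}
So an eigenvalue $\tau$ determines eigenvalues $t_n(u)$ of all $T_n(u)$. These are
entire functions. Since $\|L^{(n)}(u)\|\le2\ga^{-1}e^{\ga|\Re u|}$ for all $n$,
we have
\begin{equation}
\label{growth}
|t_n(u)|\le n\,(2/\ga)^N e^{N\ga|\Re u|}.
\end{equation}

\subsection{Pl\"ucker relations}
Baxter's equation for an eigenvalue $\tau$ is
\begin{equation}
\label{Bax}
\tau(u)\,Q(u)=\phi(u+i/2)\,Q(u-i)+\phi(u-i/2)\,Q(u+i).
\end{equation}
Its solutions on a coset $z+i\Z$ with $\Re z\ne0$ form a two-dimensional space.
The discrete Wronskian of two solutions at $u\pm i/2$ is a constant multiple of
$\phi(u)$. Hence there is a unique skew-symmetric function $W(z,z')$ on pairs of
points of the coset which solves \eqref{Bax} in each variable and satisfies
$W(u+i/2,u-i/2)=\phi(u)$. It is the $2\times2$ determinant of a suitable basis of
solutions. By \eqref{fus} and induction on $n$,
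\begin{equation}
\label{tW}
t_n(u)=W(u+in/2,\,u-in/2).
\end{equation}

\begin{lem}
\label{Pl}
We have $t_n(\bar u)=\overline{t_n(u)}$ and $t_n(u+ip)=t_n(u)$. For $n\ge r\ge0$,
\begin{equation}
\label{Pluck}
t_n\bigl(u+\tfrac{ir}2\bigr)\,t_n\bigl(u-\tfrac{ir}2\bigr)=
t_{n+r}(u)\,t_{n-r}(u)+t_r\bigl(u+\tfrac{in}2\bigr)\,t_r\bigl(u-\tfrac{in}2\bigr).
\end{equation}
\end{lem}

\begin{proof}
By uniqueness, $W(z,z')=\overline{W(\bar z',\bar z)}=W(z+ip,z'+ip)$. Formula
\eqref{Pluck} is the Pl\"ucker relation for the four points $u\pm i(n+r)/2$ and
$u\pm i(n-r)/2$. The identities extend to $\Re u=0$ by continuity.
\end{proof}

\subsection{Real Bethe roots}
\label{sec real}
Let $0\le\ga<\pi/2$. For $b=1/2$ and $b=1$ set
\[
\thi_b(x)=\frac1\pi\arctan\frac{\tanh\ga x}{\tan\ga b},\qquad\text{so that}\qquad
\frac{\sh(x+ib)}{\sh(x-ib)}=-e^{-2\pi i\thi_b(x)}.
\]
These functions are odd and increasing on $\R$, and $\thi_b(\infty)=1/2-\ga b/\pi$.
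Denote $a=\thi_{1/2}'$ and $K=\thi_1'$.

Let $0\le S<N/2$ be an integer and $M=N/2-S$. Set
\[
\mathcal V=\{\,I\in\Z+(M-1)/2\ :\ |I|\le N/4\,\}.
\]
This set is symmetric about zero. It has $N/2$ elements for even $S$ and $N/2+1$
elements for odd $S$. Choose distinct $I_1,\dots,I_M\in\mathcal V$. The remaining
elements $h\in\mathcal V$ are called \emph{holes}. The Bethe equations for real
$u_1,\dots,u_M$ are
\begin{equation}
\label{BAE}
Z(u_j)=I_j,\qquad\text{where}\qquad
Z(x)=N\thi_{1/2}(x)-\sum_{l=1}^M\thi_1(x-u_l).
\end{equation}
The roots $u_j$ of a solution are distinct because the $I_j$ are distinct.

\begin{prop}
\label{exist}
There is a real solution of \eqref{BAE} such that $Q(u)=\prod_j\sh(u-u_j)$
satisfies \eqref{Bax} with an eigenvalue $\tau$. The corresponding eigenvector has
magnetization $\sum_jS^z_j=S$, and its energy and momentum are given by
\begin{equation}
\label{Ek}
E=\frac{N\Delta}4-\pi\kappa\sum_{j=1}^M a(u_j),\qquad
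k\equiv\pi M+\frac{2\pi}N\sum_{\mathrm{holes}}h\pmod{2\pi}.
\end{equation}
\end{prop}

\begin{proof}
Replace $L_l(u)$ by $L_l(u-\xi_l)$, where $\xi\in(-1,1)^N$. The Bethe equations
become
\[
\Phi_j:=\sum_{l=1}^N\thi_{1/2}(u_j-\xi_l)-\sum_{l=1}^M\thi_1(u_j-u_l)=I_j .
\]
We have $N/4+(M-1)\thi_1(\infty)<N\thi_{1/2}(\infty)$. So inverting the first sum
turns these equations into the fixed point problem for a continuous map from
$\R^M$ to a compact cube independent of $\xi$. Brouwer's theorem gives a solution,
cf.~\cite{G}. Its coordinates are again distinct.

A nontrivial combination $\sum_jc_j\,a(u_j-x)$ is not identically zero, since the
summands have distinct poles. Writing it as a rational function of $e^{2\ga x}$,
or of $x$ if $\ga=0$, we see that it has at most $2M-2<N$ real zeros. Therefore the
matrix $(\partial\Phi_j/\partial\xi_l)$ has rank $M$ at every solution with distinct
$\xi_l$. By Sard's theorem, for almost all $\xi$ every solution satisfies
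$\det(\partial\Phi_j/\partial u_l)\ne0$.

By the Gaudin--Korepin formula \cite{Ko,KBI}, the pairing of the Bethe vector with
the dual Bethe vector equals a nonzero constant times
\[
\det\Bigl(\frac{\partial\Phi_j}{\partial u_l}\Bigr)\,
\prod_{j,l}\sh\bigl(u_j-\xi_l+\tfrac i2\bigr)\sh\bigl(u_j-\xi_l-\tfrac i2\bigr)\,
\prod_{j\ne l}\frac{\sh(u_j-u_l+i)}{\sh(u_j-u_l)}.
\]
So for almost all $\xi$ the Bethe vector is nonzero. It is an eigenvector of
magnetization $S$, with the eigenvalue given by \eqref{Bax} for
$\phi(u)=\prod_l\sh(u-\xi_l)$. Normalize it and let $\xi\to0$ along a sequence for
which the roots and the vector converge. This gives the required solution and
eigenvector.

Near $u=i/2$ we have $\tau(u)=\phi(u+i/2)Q(u-i)/Q(u)+O((u-i/2)^N)$. Now \eqref{Ek}
follows from \eqref{HT} and the identity
$N\sum_j\thi_{1/2}(u_j)=\sum_jI_j=-\sum h$.
\end{proof}

\section{Dominant eigenvalue}
\label{sec dom}

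In this section $p>2$ is irrational. Let $Q$ and $\tau_0$ be given by
Proposition \ref{exist} for $S=0$. Thus $M=N/2$ and there are no holes. Objects
associated with $\tau_0$ carry the superscript $0$.

\subsection{Second solution of Baxter's equation}
The next construction follows \cite{PS}.

\begin{lem}
\label{f}
There are $c>0$ and real $\rho_1,\dots,\rho_M$ such that the function
$f(u)=cu+\sum_j\rho_j\,\ga\coth\ga(u-u_j)$ satisfies
\begin{equation}
\label{Df}
f(u+i/2)-f(u-i/2)=\frac{i\,\phi(u)}{Q(u+i/2)\,Q(u-i/2)}.
\end{equation}
Moreover, $W^0(z,z')=-i\,Q(z)\,Q(z')\bigl(f(z)-f(z')\bigr)$.
\end{lem}

\begin{proof}
The right-hand side of \eqref{Df} has period $ip$ and simple poles at $u_j\pm i/2$.
Let $\rho_j=i\phi(u_j-i/2)/\bigl(Q'(u_j)Q(u_j-i)\bigr)$ be its residue at $u_j-i/2$.
Equation \eqref{Bax} at $u=u_j$ shows that $\rho_j$ is real and that the residue at
$u_j+i/2$ is $-\rho_j$. So the difference of the two sides of \eqref{Df} is entire
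and bounded. It vanishes if $c=\lim_{x\to+\infty}\phi(x)/|Q(x+i/2)|^2$, and this
limit is positive because $2M=N$. By \eqref{Df}, the function $Qf$ solves
\eqref{Bax}, and the stated expression for $W^0$ has the required normalization.
\end{proof}

Set
\[
g(u)=f(u+ip/2)-icp/2=cu+\sum_j\rho_j\,\ga\tanh\ga(u-u_j),\qquad
Y=\Bigl[-\frac{p-1}2,\,\frac12\Bigr].
\]

\begin{lem}
\label{g}
If $\Im u\in Y$, then $\Im g(u)\ge c\,(\Im u-1/2)$.
\end{lem}

\begin{proof}
Both sides are bounded and harmonic in the strip, so it suffices to check the two
boundary lines. The functions $f$ and $g$ are real on $\R$. For real $x$, formula
\eqref{Df} at $u=x$ gives $\Im f(x+i/2)\ge0$, because $N$ is even. This is the
claim for $\Im u=-(p-1)/2$. Formula \eqref{Df} at $u=x+ip/2$ gives
\[
2\Im g(x+i/2)=\frac{\cosh^N\ga x}{\prod_j|\cosh\ga(x-u_j+i/2)|^2}>0,
\]
which is the claim for $\Im u=1/2$.
\end{proof}

\subsection{Functions $t_\al$}
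For $\al=(n,m)\in\Z_{\ge0}\times\Z$ and any eigenvalue $\tau$, set
\[
y_\al=\frac{n-mp}2,\qquad
t_\al(u)=(-1)^{(m+1)M}\,t_n\bigl(u+i(m+1)p/2\bigr).
\]
By Lemma \ref{Pl}, $t_\al(\bar u)=\overline{t_\al(u)}$. We have
\begin{equation}
\label{init}
t_{(1,0)}(u)=\Bigl(\frac{\cosh\ga u}\ga\Bigr)^N,\qquad
t_{(1,1)}(u)=\phi(u),\qquad t_{(2,1)}(u)=\tau(u).
\end{equation}
The first two functions do not depend on $\tau$ and are nonnegative on $\R$.

Let $\al=(n,m)$ and $\beta=(r,l)$ with $n\ge r$. Take $u=x+i(m+l+1)p/2$ in
\eqref{Pluck} and use the periodicity. For real $x$ this gives
\begin{equation}
\label{key}
|t_\al(x+iy_\beta)|^2=t_{\al+\beta}(x)\,t_{\al-\beta}(x)+|t_\beta(x+iy_\al)|^2 .
\end{equation}

\begin{lem}
\label{pos}
There is $c_1>0$ with the following property. If $\al=(n,m)$, $n\ge2$, and both
numbers $y_\al\pm\Im u$ lie in $Y$, then
\[
|t^0_\al(u)|\ge c_1\,(n-1)\,e^{N\ga|\Re u|}.
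\]
If in addition $u$ is real, then $t^0_\al(u)>0$.
\end{lem}

\begin{proof}
Write $y=y_\al$ and $\tilde Q(u)=\prod_j\ga^{-1}\cosh\ga(u-u_j)$, so that
$Q(u+ip/2)=i^M\tilde Q(u)$. The two arguments of $W^0$ in \eqref{tW} are
$u+ip/2+iy+imp$ and $u+ip/2-iy$. By Lemma \ref{f},
\[
t^0_\al(u)=\tilde Q(u+iy)\,\tilde Q(u-iy)\,
\bigl(cmp-ig(u+iy)+ig(u-iy)\bigr).
\]
By Lemma \ref{g}, the real part of the last factor is
\[
cmp+\Im g(u+iy)+\Im g(\bar u+iy)\ \ge\ c\,(mp+2y-1)=c\,(n-1).
\]
The points $u\pm iy$ lie in the strip $|\Im z|\le(p-1)/2$, where
$|\tilde Q(z)|\,e^{-M\ga|\Re z|}$ is bounded away from zero. This proves the
estimate. For real $u$ the last factor is real and the first two are complex
conjugate.
\end{proof}

\subsection{Euclidean algorithm}
Set $\al_1=(2,1)$ and $\beta_1=(1,0)$. Define $\al_{j+1}=\al_j+\beta_j$, and let
$\beta_{j+1}$ be the one of $\al_j,\beta_j$ with the smaller value of $|y|$.
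No ties occur because $p$ is irrational.

\begin{lem}
\label{Eu}
For every $j\ge1$ the following holds.
\begin{enumerate}
\item The numbers $y_{\al_j}$, $y_{\beta_j}$ have opposite signs. They and the
numbers $y_{\al_j}\pm y_{\beta_j}$ lie in $Y$.
\item The vectors $\beta_j$ and $\al_j-\beta_j$ belong to
$\{(1,0),(1,1),\al_1,\dots,\al_{j-1}\}$.
\item If $\beta_j=\al_l$, then $|y_{\al_j}|\le|y_{\beta_l}|$.
\end{enumerate}
\end{lem}

\begin{proof}
For $j=1$ we have $y_{\al_1}=1-p/2$, $y_{\beta_1}=1/2$ and $\al_1-\beta_1=(1,1)$.
The number $y_{\al_{j+1}}=y_{\al_j}+y_{\beta_j}$ lies between $y_{\al_j}$ and
$y_{\beta_j}$ and has the sign of the one with the larger modulus. Also
$\{\beta_{j+1},\al_{j+1}-\beta_{j+1}\}=\{\al_j,\beta_j\}$. This gives (1) and (2)
by induction.

The first coordinates of the $\al_j$ increase strictly. So $\beta_j=\al_l$ is
possible only if $\beta_{l+1}=\al_l$, that is, if $|y_{\al_l}|<|y_{\beta_l}|$.
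Since $\max(|y_{\al_j}|,|y_{\beta_j}|)$ does not increase with $j$, we get (3).
\end{proof}

\subsection{Comparison of eigenvalues}

\begin{thm}
\label{dom}
In the strip $|\Im u|\le1/2$ the function $\tau_0$ has no zeros, and
$|\tau(u)|\le|\tau_0(u)|$ for every eigenvalue $\tau$.
\end{thm}

\begin{proof}
Let $\Sigma_j$ be the strip $|\Im u|\le|y_{\beta_j}|$. By Lemma \ref{Eu}(1),
Lemma \ref{pos} applies to $\al_j$ on $\Sigma_j$. So $t^0_{\al_j}$ has no zeros
there, and by \eqref{growth} the numbers
\[
\mu_j=\sup_{u\in\Sigma_j}\,\bigl|t_{\al_j}(u)/t^0_{\al_j}(u)\bigr|
\]
are bounded independently of $j$. By \eqref{init}, we have to show that $\mu_1\le1$.

Set $\mu_0=1$ and $\mu^*_j=\max(\mu_0,\dots,\mu_j)$. By \eqref{init} and Lemmas
\ref{pos}, \ref{Eu}, for real $x$ we have
\begin{gather*}
|t_{\al_j+\beta_j}(x)|\le\mu_{j+1}\,t^0_{\al_j+\beta_j}(x),\qquad
|t_{\al_j-\beta_j}(x)|\le\mu^*_{j-1}\,t^0_{\al_j-\beta_j}(x),\\
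|t_{\beta_j}(x+iy_{\al_j})|\le\mu^*_{j-1}\,|t^0_{\beta_j}(x+iy_{\al_j})|.
\end{gather*}
Compare relation \eqref{key} for $\tau$ with the same relation for $\tau_0$, in
which both terms on the right are nonnegative. This bounds
$|t_{\al_j}/t^0_{\al_j}|$ on one boundary line of $\Sigma_j$, and by complex
conjugation on the other. The maximum principle for bounded holomorphic functions
in a strip gives
\begin{equation}
\label{logc}
\mu_j^2\le\max\bigl(\mu_{j+1}\,\mu^*_{j-1},\,(\mu^*_{j-1})^2\bigr).
\end{equation}

Suppose that $\mu_1>1$. If $\mu_0<\dots<\mu_j$, then \eqref{logc} gives
$\mu_{j+1}/\mu_j\ge\mu_j/\mu_{j-1}$. By induction $\mu_j\ge\mu_1^j$ for all $j$,
which contradicts the boundedness.
\end{proof}

\section{Lower bound}

\subsection{Energy and momentum}

\begin{thm}
\label{lower}
Let $0\le\Delta\le1$, and let $E_0$ be the least eigenvalue of $H$. Then
\begin{equation}
\label{op}
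H-E_0\ \ge\ \frac v2\,\bigl|U-U^{-1}\bigr|.
\end{equation}
That is, every eigenstate of energy $E$ and momentum $k$ satisfies
$E-E_0\ge v\,|\sin k|$.
\end{thm}

\begin{proof}
Both sides of \eqref{op} are continuous in $\ga$, so we may assume that $p>2$ is
irrational. Let $E,k$ correspond to an eigenvalue $\tau$, and let $E^0$ be the
energy corresponding to $\tau_0$. Put $F=\tau/\tau_0$. By \eqref{HT} and \eqref{Ek},
\[
F(i/2)=(-1)^{N/2}e^{ik},\qquad E-E^0=\frac{i\kappa}2\,\frac{F'(i/2)}{F(i/2)}.
\]
Hence for $y=1/2-\varepsilon$ and $\varepsilon\to0$,
\[
|\Im F(iy)|=|\sin k|+O(\varepsilon),\qquad
1-|F(iy)|^2=\frac{4\varepsilon}\kappa\,(E-E^0)+O(\varepsilon^2).
\]

By Theorem \ref{dom}, $|F|\le1$ in the strip $|\Im u|<1/2$. The function
$\tanh(\pi u/2)$ maps this strip conformally onto the unit disk and sends $\pm iy$
to $\pm ir$, where $r=\tan(\pi y/2)$. Since $F(-iy)=\overline{F(iy)}$, the
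Schwarz--Pick inequality for these two points reads
\[
2\,|\Im F(iy)|\ \le\ \frac{2r}{1-r^2}\,\bigl(1-|F(iy)|^2\bigr)
=\cot(\pi\varepsilon)\,\bigl(1-|F(iy)|^2\bigr).
\]
Letting $\varepsilon\to+0$ we get $E-E^0\ge\frac{\pi\kappa}2|\sin k|$. This holds
for all vectors of the common eigenbasis. In particular $E^0=E_0$, and \eqref{op}
follows.
\end{proof}

\begin{cor}
\label{norm}
For $0\le\Delta\le1$ there is a ground state $\Omega$ of momentum $k_0=\pi N/2$,
on which $T(u)$ has an eigenvalue $\tau_0(u)$ such that $\|T(u)\|=|\tau_0(u)|$
whenever $|\Im u|\le1/2$.
\end{cor}

\begin{proof}
For irrational $p>2$ this has been proved. For other $\ga$, take a limit of the
normalized eigenvectors.
\end{proof}

\subsection{Structure factor}
Let $\|\Omega\|=1$. For $q\in\frac{2\pi}N\Z$ set
\[
A_q=N^{-1/2}\sum_je^{iqj}S^z_j,\qquad
e_\perp=-\langle\Omega,(S^x_1S^x_2+S^y_1S^y_2)\,\Omega\rangle .
\]
The spectral measure of $H-E_0$ in the vector $A_q\Omega$ is the dynamical
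structure factor.

\begin{cor}
For every even $N$, the dynamical structure factor is supported in
$[\,v|\sin q|,\infty)$. If $\sin q\ne0$, then
$\|A_q\Omega\|^2\le e_\perp|\tan(q/2)|/v$.
\end{cor}

\begin{proof}
The vectors $A_q\Omega$ and $A_{-q}\Omega$ have equal norms, and their momenta are
$k_0\pm q$. Theorem \ref{lower} gives the first claim and the inequality in
\[
2v\,|\sin q|\,\|A_q\Omega\|^2\le
\langle\Omega,[A_{-q},[H,A_q]]\,\Omega\rangle=2e_\perp(1-\cos q).
\]
The equality is the first moment sum rule \cite{HB}, obtained by computing the
commutators.
\end{proof}

\section{Upper bound}
\label{sec up}

Let $0\le\ga<\pi/2$, and consider any real solution of \eqref{BAE}. The letter $C$
and the symbol $O$ refer to constants that depend only on $S$. An \emph{absolute}
constant depends on nothing.

\subsection{Kernels}
Set
\[
s(x)=\frac1{2\cosh\pi x},\qquad \si(x)=\int_0^xs(t)\,dt .
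\]
Then $|\si|<1/4$ and $s=\frac12\cos2\pi\si$. Moreover,
\begin{equation}
\label{s}
|s'|\le\pi s,\qquad \frac s\pi\le\frac14-|\si|\le\frac s2,\qquad
\frac12e^{-\pi|x|}\le s(x)\le e^{-\pi|x|}.
\end{equation}
The kernel
\[
K(x)=\frac{\ga\sin2\ga}{2\pi\,(\sinh^2\ga x+\sin^2\ga)}
\]
is positive, and $\int K=1-2\ga/\pi$. For $|\Im x|\le1/2$ it is bounded by an
absolute constant times $(1+|x|^2)^{-1}$. By Cauchy's estimates,
$\|K'\|_1,\|K''\|_1\le C_0$ with an absolute $C_0$. The Fourier transforms are
\[
\hat a(t)=\frac{\sinh((p-1)t/2)}{\sinh(pt/2)},\qquad
\hat K(t)=\frac{\sinh((p-2)t/2)}{\sinh(pt/2)},\qquad
\hat s(t)=\frac1{2\cosh(t/2)}.
\]
Hence $s+K*s=a$ and $\si+K*\si=\thi_{1/2}$. Define $R$ by $R+K*R=K$. The same
formulae show that $R$ is the convolution of $s$ and the positive function $a$
taken with $p-1$ in place of $p$, cf.~\cite{YY,Kz}. Therefore $0\le R\le K$.

\subsection{Counting function}
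Set
\[
\nu(x)=\frac12\sum_j\sgn(x-u_j),\qquad \delta=\nu-N\si,\qquad \psi=K*\delta,
\qquad w=\nu-Z.
\]
Since $\sum_j\thi_1(x-u_j)=K*\nu$, we have
\begin{equation}
\label{Zw}
Z=N\si-\psi,\qquad w=\delta+K*\delta,\qquad \delta=w-R*w .
\end{equation}
Set also $J(t)=\frac12\sum_j\sgn(t-I_j)$. For $|t|<N/4$,
\begin{equation}
\label{J}
J(t)-t=\chi(t)-\frac12\sum_{\mathrm{holes}}\sgn(t-h),
\end{equation}
where $\chi$ is the odd sawtooth function of period one with unit jumps at
$\Z+(M-1)/2$. In particular, $|J(t)-t|\le C$ there.

Let $D$ be a positive number with $D\ge\sup|\delta|$. For $\la>0$ denote by $B_\la$
the interval $\{x:Ns(x)\ge\la D\}$, which may be empty.

\begin{lem}
\label{bulk}
Let $\la_1=2C_0+7$. On $B_{\la_1}$ we have $Z'\ge Ns/2$, $|Z|<N/4$ and $w=J(Z)-Z$.
\end{lem}

\begin{proof}
We have $|\psi|\le D$ and $|\psi'|\le C_0D$, so $Z'\ge Ns/2$ on $B_{2C_0}$. Let
$x\in B_{\la_1}$. The inequality $|Z(x)|<N/4$ follows from \eqref{s}. If
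$x'\notin B_{2C_0}$, then
\[
N|\si(x)-\si(x')|\ge N|s(x)-s(x')|/\pi>2D.
\]
Hence $\sgn(Z(x)-Z(x'))=\sgn(x-x')$ for all real $x'$. Taking $x'=u_j$ gives
$\nu(x)=J(Z(x))$.
\end{proof}

\begin{lem}
\label{apriori}
We have $\sup|\delta|\le C$.
\end{lem}

\begin{proof}
Take $D=\sup|\delta|$ and set $d=\max_j|N\si(u_j)-I_j|=\max_j|\psi(u_j)|$. The
number $\nu(x)$ lies between $J(N\si(x)-d)$ and $J(N\si(x)+d)$. Since $J$ grows by
at most $d+1$ on an interval of length $d$, we get
\begin{equation}
\label{Dd}
D\le d+C .
\end{equation}
We may therefore assume that $d\ge D/2$. Changing the signs of all $u_j$ and $I_j$
if necessary, we may also assume that $-\psi(u_*)=d$ for some root $u_*$. Then
\begin{equation}
\label{tail}
N\bigl(1/4-\si(u_*)\bigr)\ge d\ge D/2 .
\end{equation}

By Lemma \ref{bulk}, $|w|\le C$ on $B_{\la_1}$, and $|w|\le2D$ everywhere. The
distance from $B_{\la_2}$ to the complement of $B_{\la_1}$ is at least
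$\pi^{-1}\log(\la_2/\la_1)$. Since $\delta=w-R*w$ and $0\le R\le K$, there is an
absolute $\la_2>\la_1$ such that $|\delta|\le D/4+C$ on $B_{\la_2}$. For $x\le0$ we
have $-\delta(x)\le N\si(x)+N/4\le Ns(x)/2$. Hence $-\delta\le D/4+C$ on the set
\[
G=B_{\la_2}\cup\{x\le0\ :\ Ns(x)\le D/2\}.
\]

We claim that $G$ contains an interval of length one whose distance from $u_*$ is
bounded by an absolute constant. If $u_*\le0$ and $Ns(u_*)\le D/2$, take
$[u_*-1,u_*]$. Otherwise $Ns(u_*)\ge D/2$ by \eqref{s} and \eqref{tail}. Let
$e^{\pi A}=4\la_2$. If $|u_*|\ge A+1$, then by \eqref{s} the points between $0$ and
$u_*$ whose distance from $u_*$ lies in $[A,A+1]$ belong to $B_{\la_2}$. Now let
$|u_*|<A+1$. If $Ns(1)\ge\la_2D$, take $[0,1]$. If not, then $N/D$ is bounded by an
absolute constant, and $G$ contains $(-\infty,-A']$ with an absolute $A'$. This
proves the claim.

Let $\eta$ be the integral of $K(u_*-x)$ over that interval. Then
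\[
d=-(K*\delta)(u_*)\le\Bigl(1-\frac{2\ga}\pi-\frac{3\eta}4\Bigr)D+C .
\]
As $\ga\to0$, the kernel $K$ tends to $1/(\pi(1+x^2))$ locally uniformly. So
$2\ga/\pi+3\eta/4$ is bounded below by a positive absolute constant. Together with
\eqref{Dd} this gives $D\le C$.
\end{proof}

\subsection{Energies of holes}
Set $e=\Delta/4-\pi\kappa\int a(x)s(x)\,dx$.

\begin{prop}
\label{holes}
The energy \eqref{Ek} of any real solution of \eqref{BAE} satisfies
\[
E=Ne+v\sum_{\mathrm{holes}}\cos\frac{2\pi h}N+O(1/N).
\]
\end{prop}

\begin{proof}
Integrating by parts and using $a=s+K*s$ and \eqref{Zw}, we get
\[
\sum_ja(u_j)=\int a\,d\nu=N\!\int as-\int a'\delta=N\!\int as-\int s'w .
\]
Thus $E=Ne+2v\int s'w$. Take for $D$ the constant of Lemma \ref{apriori} and put
$B=B_{\la_1}$. The functions $w,\psi,\psi',\psi''$ are $O(1)$, and the integral of
$|s'|$ over $\R\setminus B$ is $O(1/N)$. By Lemma \ref{bulk} and \eqref{J},
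\begin{equation}
\label{split}
\int s'w=\int_Bs'\,\chi(Z)-\frac12\sum_{\mathrm{holes}}\int_Bs'\sgn(Z-h)+O(1/N).
\end{equation}

On $B$ we have $s'/Z'=O(1/N)$. Since $ss''-(s')^2=-4\pi^2s^4$, also
\[
\Bigl|\Bigl(\frac{s'}{Z'}\Bigr)'\Bigr|\le C\Bigl(\frac{s^2}N+\frac1{N^2s}\Bigr).
\]
The integral of the right-hand side over $B$ is $O(1/N)$, because $1/s$ grows
exponentially and is $O(N)$ on $B$. The function $\chi$ has a bounded primitive.
So an integration by parts shows that the first integral on the right of
\eqref{split} is $O(1/N)$.

The signs of $Z-h$ and $N\si-h$ can differ only where $|N\si-h|\le D$. As
$|s'|\le\pi\si'$, the integral of $|s'|$ over this set is $O(1/N)$. Hence each hole
contributes to \eqref{split} the amount
\[
-\frac12\int_\R s'\sgn(N\si-h)+O(1/N)=\frac12\cos\frac{2\pi h}N+O(1/N).\qedhere
\]
\end{proof}

\subsection{Dispersion law}

\begin{thm}
\label{law}
There is an absolute constant $C$ such that
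\[
v\,|\sin k|\ \le\ \omega_N(k)\ \le\ v\,|\sin k|+C/N
\]
for all $0\le\Delta\le1$, all even $N\ge4$ and all $k\in\frac{2\pi}N\Z$.
\end{thm}

\begin{proof}
The left inequality is Theorem \ref{lower}. For the right one we may assume, by
continuity, that $p>2$ is irrational. The solution with $S=0$ gives a ground
state, so
\begin{equation}
\label{E0}
E_0=Ne+O(1/N)
\end{equation}
by Proposition \ref{holes}, and $\omega_N(k_0)=0$. Now take $S=1$ and the two holes
$N/4$ and $h$, where $-N/4\le h<N/4$. By Propositions \ref{exist} and \ref{holes}
there is an eigenstate with
\[
k-k_0\equiv\frac{2\pi h}N-\frac\pi2,\qquad
E-E_0=v\cos\frac{2\pi h}N+O(1/N)=v\,|\sin k|+O(1/N).
\]
Here $k-k_0$ runs through all multiples of $2\pi/N$ in $[-\pi,0)$. The holes
$-N/4$ and $-h$ give those in $(0,\pi]$.
\end{proof}

\begin{cor}
\label{region}
Let $0\le\Delta\le1$. For every even $N$, the set of pairs $(k-k_0,E-E_0)$ over all
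eigenstates lies in the region
\[
\{(q,\varepsilon)\in(\R/2\pi\Z)\times\R\ :\ \varepsilon\ge v\,|\sin q|\}.
\]
The distance from any fixed point of the region to this set is $O(1/N)$.
\end{cor}

\begin{proof}
The inclusion is Theorem \ref{lower}. For the second claim we may again assume
that $p>2$ is irrational. Fix $r\ge1$ and take $S=1+4r$, so that there are $2+4r$
holes. Choose two of them as in the previous proof, and let the others form $2r$
pairs $\pm h'$. By \eqref{Ek}, the momentum is the same as before. By
Proposition \ref{holes} and \eqref{E0}, the pairs can add to the energy any amount
in $[0,4rv]$, up to $O(1/N)$.
\end{proof}

\section{Special case $\Delta=1$}

For the isotropic chain, $\phi(u)=u^N$, and Theorem \ref{dom} has a direct proof
that needs neither the Euclidean algorithm nor a limit in $\ga$. By \cite{MTV}, the
eigenvalues $\tau$ on the multiplets of spin $S$ are exactly the polynomials for
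which \eqref{Bax} has two polynomial solutions, of degrees $N/2-S$ and $N/2+S+1$.
Define $t_n$ by \eqref{tW}. Then $t_n(u)/n$ is a polynomial in $u,n$ of total degree
at most $N$.

For $\tau_0$, Lemma \ref{f} holds with $f(u)=u+\sum_j\rho_j/(u-u_j)$. Since
$\Im f\ge0$ on the line $\Im u=1/2$, we have $\Im f(u)\ge\Im u-1/2$ above this line.
Hence for $n\ge2$ and $|\Im u|\le1/2$,
\[
|t^0_n(u)|\ge(n-1)\,|Q(u+in/2)\,Q(u-in/2)|\ge c_2\,n\,(|u|+n)^N
\]
with some $c_2>0$, and $t^0_n>0$ on $\R$. So the numbers
$\mu_n=\max(1,\sup|t_n/t^0_n|)$, where the supremum is over the strip, are bounded,
and $\mu_1=1$. Relation \eqref{Pluck} with $r=1$ reads
\[
|t_n(x+i/2)|^2=t_{n+1}(x)\,t_{n-1}(x)+(x^2+n^2/4)^N .
\]
It gives $\mu_n^2\le\mu_{n-1}\mu_{n+1}$. A bounded logarithmically convex sequence
does not increase, so $\mu_2=1$.

For $\Delta=1$ the Bethe vectors are highest weight vectors. Thus the states with
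$S=1$ used in Theorem \ref{law} are triplets, as in \cite{CP}.

\begin{example}
Let $N=4$ and $\Delta=1$. Then $Q(u)=u^2-1/12$ and $Q(u)f(u)=u^3+u/4$. The
eigenvalues are listed below.
\[
\begin{array}{c|c|c|c}
\tau(u)&\text{spin}&k&E\\ \hline
2u^4+3u^2+13/8&0&0&-2\\
2u^4+u^2-7/8&1&\pi&-1\\
2u^4+u^2\pm2u+1/8&1&\pm\pi/2&0\\
2u^4+3u^2-3/8&0&\pi&0\\
2u^4-3u^2+1/8&2&0&1
\end{array}
\]
The first row is $\tau_0$. For $k=\pm\pi/2$, Theorem \ref{lower} says that
$2\ge\pi/2$.
\end{example}

\end{document}
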